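\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Finiteness of polarisations]
{Finiteness theorem for polarisations over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
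\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\begin{abstract}
We prove that a regular projective variety with semi-ample canonical or anti-canonical divisor, over any field of positive characteristic, has only finitely many polarisations with a given Hilbert polynomial up to automorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Narasimhan and Nori proved that an abelian variety has, up to automorphisms, only finitely many polarisations of a given degree \cite{NN81}. Sterk obtained the same result for complex K3 surfaces \cite{Ste85}, and Szendr\H{o}i for complex Calabi--Yau threefolds \cite{Sze99}. The cone conjecture of Morrison and Kawamata (\cite{Mor93}, \cite{Kaw97}) predicts this finiteness for all varieties with torsion canonical divisor. Serebrennikov recently proved the prediction in characteristic zero \cite{Ser26}. In positive characteristic it is known for abelian varieties and for the surfaces where the cone conjecture has been established (e.g.\ \cite{LM18}, \cite{BMS26}). We settle the problem for regular varieties in positive characteristic, in every dimension, and we allow the canonical divisor to be semi-ample.

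\begin{thm}\label{main}
Let $k$ be a field of positive characteristic. Let $X$ be a regular projective variety of dimension $n$ over $k$ such that $K_X$ or $-K_X$ is semi-ample. Then, for every $d$, the numerical classes of ample Cartier divisors $L$ with
\[
L^n\leq d\quad\text{and}\quad |K_X\cdot L^{n-1}|\leq d
\]
form finitely many orbits under $\Aut(X/k)$.
\end{thm}

The theorem applies to all smooth projective varieties with $K_X\equiv 0$ over an algebraically closed field, by \cite[Theorem 1.1]{FZ26}. It applies to all regular projective surfaces with $K_X$ nef, by \cite[Theorem 1.1]{Tan20}. It also has the following consequence of Torelli type.

\begin{cor}\label{torelli}
Let $X$ be as in Theorem \ref{main}. Let $\Gamma$ be the group of automorphisms of $\Num(X)$ preserving the top intersection form, the ample cone and the class of $K_X$. Then the image of $\Aut(X/k)$ has finite index in $\Gamma$.
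\end{cor}

Imperfect fields enter even when $k$ is algebraically closed. The generic fibre of the fibration defined by $\pm K_X$ is regular, but it need not be geometrically normal or geometrically reduced. We therefore work with regular varieties throughout. For these we prove a Northcott property (Theorem \ref{northcott}): over a finitely generated field, there are only finitely many polarised regular varieties with torsion canonical divisor whose dimension, index, degree and height are bounded. This is analogous to the finiteness theorem for abelian varieties of bounded height over function fields (see \cite{MB85}).

\subsection{Sketch of the proof}

Suppose that $K_X\sim_{\Q}0$ and that the base field is $\F_p(u_1,\dots,u_r)$. We look for equations of $(X,L)$ whose coefficients have bounded degree, since there are only finitely many such equations. As a first step, we show that a bounded multiple of $L$ is very ample (Proposition \ref{uniform}).

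\subsubsection{One variable}

Spread $X$ out to $\X\to\PP^1$, with fibre class $H$, and extend $L$ to a divisor $\LL$. Twist $\LL$ so that it is only just $\Q$-effective. Suppose that a multiple of $\LL+tH$ has no base point on $X$. The trace of Frobenius then gives the same property for a smaller value of $t$, unless $t$ is already bounded (Proposition \ref{poles}). Thus $X$ is embedded by sections with bounded poles. Together with the choice of the twist, this bounds the equations.

\subsubsection{Several variables}

For each $i$, the same argument gives equations of bounded degree in $u_i$. The difficulty is that the coordinates depend on $i$. Positivity arguments over a higher-dimensional base usually pass through the products $X\times\dots\times X$, and these are not regular here.

We use instead elimination of imaginaries for separably closed fields. It gives a complete invariant of $(X,L)$ over the separable closure, which can be estimated one variable at a time. Hence there are finitely many classes over the separable closure. To return to the base field, we attach to $(X,L)$ an effective divisor that does not depend on coordinates. Its closure in $\X$ is small in all directions at once, and we apply Proposition \ref{poles} again.

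\begin{rem}
Passing from effectivity to positivity in a family with nef relative anti-canonical divisor is an idea found in \cite{Cao19} and \cite{PZ19}. Frobenius on the total space is used to handle singular fibres in \cite{EP23}. The self-improving inequality goes back to Viehweg (cf.\ \cite{PS14}), and the passage from jets to adjoint linear systems follows \cite{MS14}. We know of no reference for uniform very ampleness in higher dimension in positive characteristic (cf.\ \cite{Ros26}), so we prove the case that we need.
\end{rem}

\begin{rem}
Semi-ampleness of $-K_X$ cannot be weakened to nefness, as the blowup of $\PP^2$ at nine very general points shows. We do not prove the cone conjecture itself.
\end{rem}

\section{Preliminaries}

\subsection{Notation}

All fields have characteristic $p>0$, and $q$ denotes a power of $p$. Varieties are integral. We write $\Num(X)$ for the group of Cartier divisors modulo numerical equivalence. A Weil divisor is {\em $\Q$-effective} if a positive multiple is linearly equivalent to an effective divisor. For discrepancies and the negativity lemma, see \cite{Kol13}.

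\begin{nota}\label{field}
Let $E$ be a finitely generated field, with separable closure $E^s$. Let $\F$ be the algebraic closure of $\F_p$ in $E$. Fix a separating transcendence basis $u=(u_1,\dots,u_r)$ of $E$, and let $P:=(\PP^1_{\F})^r$, with function field $\F(u)$.

For $1\leq i\leq r$, put $E_i:=\F(u_j\mid j\neq i)$. Let $S_i$ be the normalisation of $\PP^1_{E_i}$ in $E$. For $a\in E$, let $\hgt_i(a)$ be the degree over $E_i$ of the polar divisor of $a$ on the curve $S_i$. For a tuple or a matrix, $\hgt_i$ is the maximum over its entries.
\end{nota}

\begin{nota}\label{model}
Let $X$ be a regular projective variety of dimension $n\geq1$ over $E$, with $H^0(X,\MO_X)=E$ and $K_X\sim_{\Q}0$. Then $X$ is geometrically irreducible \cite[Lemma 2.2]{Tan18}. Put $w:=n+r$.

A {\em model} of $X$ is a normal projective variety $\X$ over $\F$ with a morphism $\X\to P$ whose generic fibre is $X$. It is geometrically normal and geometrically integral of dimension $w$, and $K_{\X}|_X\sim K_X$. Let $H$ be the pull-back of $\MO_P(1,\dots,1)$. For a small non-empty open set $U\subset P$, the preimage $\X_U$ is smooth over $\F$ and flat over $U$. Its closed fibres $\X_s$ are Cohen--Macaulay, but may be non-reduced.

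A Weil divisor on $\X$ is {\em free along} $X$ (resp.\ {\em very ample along} $X$) if its global sections span over $E$ a base point free (resp.\ very ample) linear system on $X$.
\end{nota}

\subsection{Separation of jets}

In this subsection the base field is $\overline{\F}_p$.

\begin{lem}\label{jets}
Let $Y$ be a variety that is projective over an affine variety. Let $x,y$ be smooth closed points of $Y$, let $N$ be an ample Cartier divisor, and let $t\in\Z_{>0}$. Assume that
\[
N\cdot C\geq(2t+1)\mult_zC
\]
for $z\in\{x,y\}$ and every complete curve $C\subset Y$. Then, for any Cartier divisor $N'$ and all $j\gg0$, the global sections of $N'+jN$ surject onto $\MO_Y/(\m_x^{tj}\cap\m_y^{tj})$.
\end{lem}

\begin{proof}
Let $\mu$ be the blowup of the set $\{x,y\}$, with exceptional divisor $G$. Then $\mu^*N-(t+\frac12)G$ is nef over the affine base, and $\mu^*N-\delta G$ is ample for small $\delta>0$. Hence $\mu^*N-tG$ is ample. Since $R\mu_*\MO(-aG)=\m_x^a\cap\m_y^a$ for $a\geq0$, Serre vanishing gives the claim.
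\end{proof}

\begin{lem}\label{trace}
Let $Y$ be a normal variety and $N$ a Weil divisor. Let $I$ be the ideal of a finite subscheme of the smooth locus. Assume that the image of
\[
H^0(Y,K_Y+qN)\to\MO_Y/I^{[q]}
\]
contains all multiples of an element $g$ that has order less than $q$ at each point of this subscheme. Then $H^0(Y,K_Y+N)\to\MO_Y/I$ is surjective.
\end{lem}

\begin{proof}
Write $q=p^e$ and consider the trace map
\[
\mathrm{Fr}^e_*\MO_Y(K_Y+qN)\to\MO_Y(K_Y+N).
\]
At a smooth point $z$, it generates $\mathrm{Hom}(\mathrm{Fr}^e_*\MO_{Y,z},\MO_{Y,z})$ as an $\mathrm{Fr}^e_*\MO_{Y,z}$-module. It sends $I^{[q]}$ into $I$. It sends $g\MO_{Y,z}$ onto $\MO_{Y,z}$, because $g\notin\m_z^{[q]}$.
\end{proof}

If $\dim Y=w$, then $\m_z^{(w+1)q}\subset(\m_z^2)^{[q]}$. So, to separate points and tangent vectors by Lemma \ref{trace}, it is enough to work modulo $\m_x^{(w+1)q}\cap\m_y^{(w+1)q}$.

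\begin{lem}\label{isolated}
Let $Y$ be a smooth variety, projective over an affine variety $U$, and let $Y_s$ be a closed fibre. Let $\sigma_0,\dots,\sigma_n$ be sections of a line bundle $N$ on $Y$. Let $z_1,\dots,z_b$ be distinct isolated points of $Y_s\cap\{\sigma_1=\dots=\sigma_n=0\}$ at which $\sigma_0\neq0$. Then $H^0(Y,K_Y+(n+1)N)$ surjects onto $\bigoplus_i\MO_Y/\m_{z_i}$.
\end{lem}

\begin{proof}
Let $Y'$ be the normalised graph of $(\sigma_0:\dots:\sigma_n)$, with projections $\mu:Y'\to Y$ and $\psi:Y'\to\PP^n\times U$. The $z_i$ are isolated in the fibre of $\psi$ over $y:=((1:0:\dots:0),s)$. Put $\mathcal G:=\psi_*\mu^*\omega_Y$. By the Stein factorisation of $\psi$, the map
\[
\mathcal G/\m_y^{[q]}\mathcal G\to\bigoplus_i\omega_Y/\m_{z_i}^{[q]}\omega_Y
\]
is surjective. For $q\gg0$ the sheaf $\mathcal G(q)$ is globally generated. Moreover, $H^0(\PP^n\times U,\MO(nq))$ surjects onto $\MO/\m_y^{[q]}$. Hence $H^0(\mathcal G((n+1)q))$ surjects onto $\mathcal G/\m_y^{[q]}\mathcal G$.

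We have $\psi^*\MO(1)\subset\mu^*N$, with equality near the $z_i$. So these sections are sections of $K_Y+q(n+1)N$, and Lemma \ref{trace} applies with $g=1$.
\end{proof}

\subsection{Hilbert polynomials}

\begin{lem}\label{hilbert}
Let $X$ be as in Notation \ref{model}, and let $M$ be very ample with $M^n\leq d$. Then the Hilbert polynomial of $M$ lies in a finite set depending only on $n,r,d$. Moreover, there is $j=j(n,r,d)>0$ such that the following hold.
\begin{enumerate}
\item For every very ample system $V\subset H^0(X,M)$, the map $\Sym^jV\to H^0(X,jM)$ is surjective, and its kernel defines $X$ as a scheme.
\item $h^0(X,M)$ and $h^0(X,jM)$ are bounded in terms of $n,r,d$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $X$ in $\PP^N_E$ by $|M|$. Both schemes are localisations of smooth $\F$-schemes. Hence $\Omega_{X/\F}$ is locally free of rank $w$ with determinant $\omega_X$, and the conormal sequence
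\[
0\to\mathcal N^{\vee}\to\Omega_{\PP^N_E/E}|_X\oplus\MO_X^{\oplus r}\to\Omega_{X/\F}\to0
\]
is exact. Thus $\mathcal E:=\Omega_{X/\F}(2M)$ is globally generated, and $c_1(\mathcal E)\equiv2wM$.

The Schur numbers $s_\mu(\mathcal E)\cdot M^{n-|\mu|}$ are non-negative integers \cite[Example 12.1.7]{Ful98}. The class $c_1^i$ is a combination of all the $s_\mu$ with $|\mu|=i$, with positive integer coefficients. So these numbers are bounded. Therefore all Chern numbers formed from $\Omega_{X/\F}$ and $M$ are bounded.

The virtual tangent bundle of $X$ over $E$ is $[\Omega_{X/\F}^{\vee}]-r[\MO_X]$. The first claim now follows from Riemann--Roch for local complete intersections \cite[Corollary 18.3.1]{Ful98}. The others follow from Gotzmann's theorem \cite{Got78}, which bounds the regularity of the ideal sheaf of a projective subscheme in terms of its Hilbert polynomial alone.
\end{proof}

\subsection{Invariant divisors}

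The automorphism group of a polarised regular variety with $K_X\sim0$ may be infinite, as for quasi-elliptic curves. The next lemma replaces finiteness.

\begin{lem}\label{invariant}
Let $X$ be as in Notation \ref{model}, embedded in $\PP^{N-1}_E$ by a complete linear system. Let $G\subset\GL_N(E^s)$ be the stabiliser of $X_{E^s}$. Then there is a form $Q$ of positive degree over $E$ whose restriction to $X_{E^s}$ is non-zero and is an eigenvector of every element of $G$.
\end{lem}

\begin{proof}
Let $\overline G$ be the Zariski closure of the image of $G$ in $\mathrm{PGL}_N$. It is a smooth affine group over $E^s$ preserving the regular variety $X_{E^s}$.

Suppose that $\overline G$ contains $\mathbb G_m$. Choose coordinates that are weight vectors; none of them vanishes on $X_{E^s}$. The function field is generated by their ratios. Hence it equals $E'(t)$, where $E'$ is generated by the Laurent monomials of weight zero in these ratios, and $t$ is such a monomial of least positive weight. The element $t$ has infinite orbit, so it is transcendental over $E'$. We obtain a birational morphism $\psi:Y\times\PP^1\to X_{E^s}$ with $Y$ a regular variety. Since $X_{E^s}$ is regular, $K_{Y\times\PP^1}-\psi^*K_{X_{E^s}}$ is effective. Its degree on a general ruling is $-2$, which is absurd.

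Thus $\overline G$ contains no non-trivial torus. Since geometrically maximal tori exist over $E^s$ and are split, $\overline G^0$ is unipotent.

Let $W$ be the space of restrictions of linear forms to the variety $(X_{\overline E})_{\mathrm{red}}$. By Borel's fixed point theorem, $\overline G^0(\overline E)$ fixes a line in $W$. Multiplying the finitely many translates of this line gives a form $Q_1$ over $\overline E$ whose restriction to $(X_{\overline E})_{\mathrm{red}}$ is a non-zero eigenvector of $G$. For $q\gg0$, the form $Q_1^q$ is defined over $E^s$ and is an eigenvector on $X_{\overline E}$ itself. Let $Q$ be the product of its Galois conjugates. This works because $G$ is Galois stable and $X_{E^s}$ is integral.
\end{proof}

\section{Bounded embeddings}

\subsection{Uniform very ampleness}

\begin{prop}\label{uniform}
There is a positive integer $m_1$, depending only on $n$ and $r$, such that $m_1L$ is very ample for every $X$ as in Notation \ref{model} and every ample Cartier divisor $L$ on $X$.
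\end{prop}

\begin{proof}
Let $m$ be the least positive integer such that $mL+iK_X$ is very ample for all $i\in\Z$. It exists because $K_X$ is torsion. It is enough to bound $m$.

Take a model and extend scalars to $\overline\F$. Choose an affine open set $U\subset P$ such that $Y:=\X_U$ is smooth and is flat over $U$, and $L$ extends to $Y$. Put $A:=mL$. Shrinking $U$, we may assume that $K_Y$ is torsion and that every $A+iK_Y$ is very ample over $U$.

For a closed subvariety $Z$ of a closed fibre $Y_s$, let $W_Z(c)\subset H^0(Y,cA)$ be the space of sections vanishing on $Z$, and let $h_Z(c)$ be its codimension. The function $h_Z$ is non-decreasing.

\setcounter{step}{0}
\begin{step}\label{u1}
Let $c\geq1$ and $\dim Z\geq 1$. If $Z$ is an irreducible component of the zero set of $W_Z(c)$ in $Y_s$, then $h_Z((n+1)c+1)\geq m$.
\end{step}

\begin{proof}[Proof of Step \ref{u1}]
Put $e:=\dim Z$. Choose $f_1,\dots,f_{n-e}\in W_Z(c)$ such that $Z$ is a component of their zero set in $Y_s$. Take general $l_0,\dots,l_e\in H^0(Y,A)$. The set $Z\cap\{l_1=\dots=l_e=0\}$ consists of $A^e\cdot Z=m^eL^e\cdot Z\geq m$ points. They lie on no other component of that zero set, and $l_0$ does not vanish at them.

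Apply Lemma \ref{isolated} to $l_0^c,\dots,l_e^c,f_1,\dots,f_{n-e}$. We obtain $m$ sections of $K_Y+(n+1)cA$ that are linearly independent on $Z$. Multiply them by a section of $A-K_Y$ that is non-zero on $Z$.
\end{proof}

\begin{step}\label{u2}
There is $\gamma$, depending only on $n$, such that $h_C(\gamma)\geq m$ for every complete curve $C\subset Y$.
\end{step}

\begin{proof}[Proof of Step \ref{u2}]
Put $\gamma_n:=n+2$ and $\gamma_e:=(n+1)\gamma_{e+1}+1$. We show $h_Z(\gamma_e)\geq m$ by descending induction on $e=\dim Z\geq1$. For $e=n$, use Step \ref{u1} with $c=1$.

Let $e<n$ and $c:=\gamma_{e+1}$. If Step \ref{u1} applies, we are done. Otherwise the zero set of $W_Z(c)$ in $Y_s$ has a component $Z'\supsetneq Z$. Then $W_{Z'}(c)=W_Z(c)$, so $h_Z(\gamma_e)\geq h_{Z'}(c)\geq m$ by induction. Take $\gamma:=\gamma_1$.
\end{proof}

\begin{step}\label{u3}
Put $j:=4(w+2)\gamma$. Then $m\leq\binom{w+j-1}{w}$.
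\end{step}

\begin{proof}[Proof of Step \ref{u3}]
Assume the contrary. Let $x$ be a closed point of a complete curve $C\subset Y$. The binomial coefficient is the length of $\MO_Y/\m_x^j$. By Step \ref{u2}, some section of $\gamma A$ lies in $\m_x^j$ and is non-zero on $C$. Hence $\gamma mL\cdot C\geq j\mult_xC$.

It follows that, for every $i$, the divisor $N:=\lceil m/2\rceil L+(i-1)K_Y$ satisfies $N\cdot C\geq2(w+2)\mult_xC$. By Lemma \ref{jets} with $t=w+1$ and Lemma \ref{trace}, the divisor $K_Y+N$ separates points and tangent vectors of $Y$. Thus $\lceil m/2\rceil L+iK_X$ is very ample for all $i$. Since $m\geq2$, this contradicts the choice of $m$.
\end{proof}

We may take for $m_1$ the factorial of the bound in Step \ref{u3}.
\end{proof}

\subsection{Sections with bounded poles}

\begin{dfn}\label{type}
Let $\ell\geq1$ and $h\geq0$ be integers. A variety $X$ as in Notation \ref{model} has {\em type} $(\ell,h)$ if $\ell K_X\sim0$ and some model satisfies
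\[
|\ell(hH-K_{\X})|\neq\emptyset.
\]
We always equip $X$ with such a model.
\end{dfn}

The integer $h$ plays the role of the Faltings height. Every $X$ has some type, since a multiple of $K_{\X}$ is linearly equivalent to a divisor that does not dominate $P$. The members of the above linear system are disjoint from $X$.

\begin{prop}\label{poles}
Fix $E,u,n,\ell,h$ and $d$. There are positive integers $m$ and $c$ with the following property. Let $X$ have type $(\ell,h)$. Let $\LL$ be a $\Q$-effective Weil divisor on $\X$ such that $L:=\LL|_X$ is very ample and $L^n\leq d$. Then $H^0(\X,m\LL+cH)$ spans $H^0(X,mL)$ over $E$.
\end{prop}

\begin{proof}
Put $d_1:=[E:\F(u)]d$, $\epsilon:=1/(d_1+1)$ and $m_0:=3w+7$. Let $T$ be the set of $t\in\Q_{\geq0}$ such that a positive multiple of $\LL+tH$ is free along $X$. It is not empty, because $L$ is globally generated.

\setcounter{step}{0}
\begin{step}\label{p1}
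If $t\in T$ and $a\geq(m_0-\epsilon)t+m_0$ is an integer, then $K_{\X}+m_0\LL+aH$ is very ample along $X$.
\end{step}

\begin{proof}[Proof of Step \ref{p1}]
Extend scalars to $\overline\F$. Choose an effective divisor $D\sim\beta\LL$ with $\beta>0$. Choose $\nu\in3\Z_{>0}$ such that $\nu t\in\Z$ and $\nu(\LL+tH)$ is free along $X$. In each residue class modulo $\nu$, choose an integer $b'$ such that $K_X+b'L$ is globally generated. Then choose $a'$ such that $K_{\X}+b'\LL+a'H$ is free along $X$.

Take an open set $U\subset P$ so small that the following hold.
\begin{itemize}
\item $\X_U$ is smooth and is flat over $U$, and $\LL$ is very ample over $U$.
\item $D$ contains no component of a fibre over $U$.
\item The finitely many systems chosen above have no base point on $\X_U$.
\end{itemize}
Fix closed points $x,y\in\X_U$. Put $c_q:=\lfloor(m_0-1)q/\nu\rfloor$, and write
\begin{equation}\label{split}
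K_{\X}+q(m_0\LL+aH)\sim\lfloor\epsilon q/\beta\rfloor D+c_q\nu(\LL+(t+1)H)+R_q,
\end{equation}
where $R_q=K_{\X}+b_q\LL+a_qH$. We examine the three terms for $q\gg0$.

For the first term, cut the fibre through $x$ by $n-1$ general hyperplanes through $x$, in the embedding given by $\LL$. The result is a Cohen--Macaulay curve. It meets $D$ in a finite scheme of length at most $\beta d_1$, and the length at $x$ is at least $\mult_xD$. So the first term has multiplicity at most $\epsilon d_1q<q$ at $x$, and likewise at $y$.

For the second term, the system $|\nu(\LL+tH)|$ defines a finite morphism $\X_U\to\PP^{N}\times U$. Let $Y$ be the normalisation, in the function field of $\X$, of the closure of its image in $\PP^N\times P$. Then $\X_U$ is the preimage of $U$ in $Y$. Let $A$ be the pull-back to $Y$ of $\MO(1)\boxtimes\MO_P(\nu,\dots,\nu)$; it is ample.

Let $C\subset Y$ be a curve through $z\in\{x,y\}$. If $C$ is contracted in $P$, then $A\cdot C=\nu\LL\cdot C\geq\nu\mult_zC$. Otherwise $A\cdot C\geq\nu H\cdot C\geq\nu\mult_zC$. Since $c_q\nu/3\geq(w+1)q$, Lemma \ref{jets} shows that the sections of $c_qA$ surject onto
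\[
\MO/(\m_x^{(w+1)q}\cap\m_y^{(w+1)q}).
\]
The map $\X\dashrightarrow Y$ is defined in codimension one. The pull-back of $A$ is a subsheaf of $\MO_{\X}(\nu(\LL+(t+1)H))$, with equality on $\X_U$. Hence the sections of the second term also surject onto this quotient.

For the third term, we have $b_q/q\to1-\epsilon>0$ and
\[
(a_q-tb_q)/q\to a-(m_0-\epsilon)t-(m_0-1)>0.
\]
So $R_q$ is the sum of one of the divisors $K_{\X}+b'\LL+a'H$ and non-negative multiples of $\nu(\LL+tH)$ and $H$. It therefore has a section vanishing at neither $x$ nor $y$.

Multiply sections according to (\ref{split}) and apply Lemma \ref{trace}. We find that $K_{\X}+m_0\LL+aH$ separates points and tangent vectors of $\X_U$. As $\X_U$ is proper over $U$, its sections define a closed immersion over $U$.
\end{proof}

\begin{step}\label{p2}
There is $c_0$, depending only on the fixed data, such that $\ell m_0\LL+c_0H$ is very ample along $X$.
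\end{step}

\begin{proof}[Proof of Step \ref{p2}]
Let $t\in T$ and $a:=\lceil(m_0-\epsilon)t\rceil+m_0$. Take $\ell$ times the divisor of Step \ref{p1} and add a member of $|\ell(hH-K_{\X})|$. This shows that
\[
\ell(m_0\LL+(a+h)H)
\]
is very ample along $X$. In particular $(a+h)/m_0\in T$. Letting $t$ tend to $t_0:=\inf T$, we get
\[
m_0t_0\leq(m_0-\epsilon)t_0+m_0+1+h.
\]
Hence $t_0\leq(m_0+1+h)/\epsilon$. Now choose $t\in T$ with $t\leq t_0+1$. Then $a$ is bounded, and the claim follows because $H$ is base point free.
\end{proof}

Let $j$ be given by Lemma \ref{hilbert} for the degree $(\ell m_0)^nd$. By Step \ref{p2} and Lemma \ref{hilbert}(1), the integers $m:=j\ell m_0$ and $c:=jc_0$ have the required property.
\end{proof}

\section{Finiteness theorems}

\subsection{Torsion canonical divisor}

\begin{thm}\label{northcott}
Fix $E,u,n,\ell,h$ and $d$. Consider the pairs $(X,L)$, where $X$ has dimension $n$ and type $(\ell,h)$, and $L$ is an ample line bundle with $L^n\leq d$. There is a positive integer $m_2$ such that the pairs $(X,m_2L)$ fall into finitely many isomorphism classes over $E$.
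\end{thm}

We need two definitions. Let $M$ be very ample of bounded degree, and take $j$ from Lemma \ref{hilbert}. A basis $\mathbf e=(e_1,\dots,e_N)$ of $H^0(X,M)$ gives a surjection
\[
E[T_1,\dots,T_N]_j\to H^0(X,jM).
\]
The {\em Hilbert point} $x(\mathbf e)$ is the reduced row echelon matrix of its kernel. This matrix has bounded size, and together with $N$ it determines $(X,M)$.

Next, put $\X_i:=\X\times_P\PP^1_{E_i}$. It is a normal projective variety over $E_i$, and it maps to $S_i$ with generic fibre $X$. For a Weil divisor $\LL$ on $\X$ with $\LL|_X$ ample, define
\[
\tau_i(\LL):=\sup\{t\in\Q\mid(\LL-tH)|_{\X_i}\text{ is }\Q\text{-effective}\}.
\]
This is a real number, and $\tau_i(\LL+H)=\tau_i(\LL)+1$.

\begin{lem}\label{height}
In the situation of Proposition \ref{poles}, let $\mathbf e$ be a basis of $H^0(X,mL)$ consisting of sections of $m\LL+cH$. If $\tau_i(\LL)\leq\tau$, then $\hgt_i(x(\mathbf e))$ is bounded in terms of $\tau$ and the fixed data.
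\end{lem}

\begin{proof}
Let $\mathcal F$ be the direct image on $S_i$ of $\MO_{\X_i}(j(m\LL+cH))$. It is locally free of bounded rank $\rho$. Its direct image on $\PP^1_{E_i}$ is a sum of $\rho[E:\F(u)]$ line bundles. By the definition of $\tau_i$, each has degree at most $j(m\tau+c)$. So $h^0(\mathcal F)$ is bounded.

Let $\mathcal I\subset\mathcal F$ be the subsheaf generated by the monomials of degree $j$ in $\mathbf e$. It has rank $\rho$, and
\[
\deg\mathcal I=\chi(\mathcal I)-\rho\chi(\MO_{S_i})\leq h^0(\mathcal F)-\rho\chi(\MO_{S_i}).
\]
The Pl\"ucker coordinates of the kernel are sections of $\det\mathcal I$. Up to sign, the entries of $x(\mathbf e)$ are ratios of them. Hence $\hgt_i(x(\mathbf e))\leq\deg\mathcal I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{northcott}]
By Proposition \ref{uniform}, we may assume that $L$ is very ample. If $r=0$, then $E$ is finite and there are only finitely many Hilbert points. Assume $r\geq1$.

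Take $m$ and $c$ from Proposition \ref{poles}, and put $M:=mL$. We may fix $N=h^0(X,M)$ and the Hilbert polynomial of $M$. The $\GL_N(E^s)$-orbit of $x(\mathbf e)$ does not depend on the basis $\mathbf e$ of $H^0(X,M)$.

\setcounter{step}{0}
\begin{step}\label{n1}
Only finitely many $\GL_N(E^s)$-orbits occur.
\end{step}

\begin{proof}[Proof of Step \ref{n1}]
For each $i$, extend $L$ to a Weil divisor $\LL_i$ on $\X$ with $0<\tau_i(\LL_i)\leq1$. A multiple of $\LL_i$ has a non-zero section on $\X_i$. After adding to $\LL_i$ a divisor disjoint from $\X_i$, we may therefore assume that $\LL_i$ is $\Q$-effective on $\X$.

Proposition \ref{poles} gives a basis $\mathbf e_i$ of $H^0(X,M)$ consisting of sections of $m\LL_i+cH$. By Lemma \ref{height}, $\hgt_i(x(\mathbf e_i))$ is bounded. Lying in the same $\GL_N(E^s)$-orbit is a definable equivalence relation on echelon matrices. So Proposition \ref{definable}(2) applies.
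\end{proof}

From now on we fix one orbit $\Omega$, and constants may depend on $\Omega$.

\begin{step}\label{n2}
There are constants $a\in\Z_{>0}$ and $\tau$ such that every pair with orbit $\Omega$ has a divisor $D\in|aM|$ whose closure $\mathcal D\subset\X$ satisfies $\tau_i(\mathcal D)\leq\tau$ for all $i$.
\end{step}

\begin{proof}[Proof of Step \ref{n2}]
Fix one pair $(X_0,M_0)$ with Hilbert point $x_0\in\Omega$. Let $Q$ be given by Lemma \ref{invariant} for $X_0$, and put $a:=\deg Q$. Let $I_a$ be the space of forms of degree $a$ over $E^s$ that vanish on $(X_0)_{E^s}$. For $x=gx_0\in\Omega$, let $y(x)$ be the reduced row echelon matrix of the subspace
\[
g(I_a+E^sQ).
\]
By the choice of $Q$, this is independent of $g$. So $y$ is a $\GL_N(E^s)$-equivariant function on $\Omega$, definable over $E$.

Let $(X,M)$ have orbit $\Omega$. By Proposition \ref{definable}(1), the subspace $y(x(\mathbf e))$ is defined over $E$. Evaluating it at $\mathbf e$ gives a line in $H^0(X,aM)$. By equivariance, this line does not depend on $\mathbf e$. Let $D$ be its divisor.

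Fix $i$ and compute $D$ in the basis $\mathbf e_i$. By Proposition \ref{definable}(1), it is cut out by a form $Q_i$ of bounded $\hgt_i$, namely a suitable row of $y(x(\mathbf e_i))$. The polar divisors on $S_i$ of the coefficients of $Q_i$ are dominated by the pull-back of one divisor on $\PP^1_{E_i}$ of bounded degree $c'$. Hence $Q_i(\mathbf e_i)$ gives an effective divisor on $\X_i$ that contains $\mathcal D|_{\X_i}$ and is linearly equivalent to $am\LL_i+(ac+c')H$. Therefore $\tau_i(\mathcal D)\leq am+ac+c'$.
\end{proof}

The divisor $\mathcal D$ is effective, and $\mathcal D|_X\sim aM$ is very ample of bounded degree. Apply Proposition \ref{poles} and Lemma \ref{height} to $\mathcal D$. For a constant $m'$, we obtain a basis of $H^0(X,m'aM)$ whose Hilbert point has bounded $\hgt_i$ for all $i$ at once. By Lemma \ref{ht-basic}(2), there are finitely many such Hilbert points. Take for $m_2$ a common multiple of the integers $m'am$ over the finitely many orbits.
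\end{proof}

\subsection{Relative version}

We use generic members of base point free linear systems. Such a member is defined over a purely transcendental extension of the base field, and it is a localisation of a projective bundle over the given variety. Hence it is flat over that variety. It is integral when non-empty, and it is regular (resp.\ normal) if the variety is.

\begin{thm}\label{relative}
Let $k$ be a field of positive characteristic. Let $f:X\to B$ be a morphism from a regular projective variety of dimension $n$ to a normal projective variety over $k$, with $f_*\MO_X=\MO_B$. Assume that $K_X$ is $\Q$-linearly equivalent to the pull-back of a $\Q$-Cartier $\Q$-divisor on $B$. Let $F$ be the pull-back of a very ample divisor on $B$. Then, for every $d$, the ample classes $L\in\Num(X)$ with $(L+F)^n\leq d$ form finitely many orbits under $\Aut(X/B)$.
\end{thm}

\begin{proof}
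The data, together with generators of $\Num(X)$, descend to a finitely generated subfield. Regularity, normality and ampleness descend as well. So we may assume that $k$ is finitely generated.

Put $b:=\dim B$, $e:=n-b$ and $E:=k(B)$. Let $X_\eta$ be the generic fibre. The degree of $L$ on $X_\eta$ is at most $d$. By Theorem \ref{northcott}, for some $m$ the pairs $(X_\eta,mL|_{X_\eta})$ fall into finitely many isomorphism classes over $E$. (This is trivial if $e=0$.) It is enough to treat one class. Fix $L_0$ in it, and enlarge $m$ so that $M_0:=mL_0$ is very ample.

For each $L$ in this class, we get a birational map $\varphi:X\dashrightarrow X$ over $B$ such that $\varphi^*(mL)\sim M_0$ on $X_\eta$.

\setcounter{step}{0}
\begin{step}\label{r1}
The map $\varphi$ is an isomorphism in codimension one. Moreover, it is enough to bound $D\cdot M_0^{n-1}$, where $D:=\varphi^*(mL)$.
\end{step}

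\begin{proof}[Proof of Step \ref{r1}]
Let $p_1,p_2:W\to X$ be the projections from the normalised graph. Write $K_W=p_i^*K_X+R_i$. Since $X$ is regular, $R_i$ is effective and its components are exactly the $p_i$-exceptional divisors. The assumption on $K_X$ gives $R_1\sim_{\Q}R_2$. As $R_1$ is effective and exceptional, $R_1=R_2$. This proves the first claim.

By the negativity lemma on $W$, both $\varphi$ and $\varphi^{-1}$ preserve numerical equivalence of divisors. Pseudo-effective classes of bounded $M_0$-degree form a compact set. So a bound on $D\cdot M_0^{n-1}$ leaves finitely many numerical classes $D$.

Suppose that $\varphi^*(mL)\equiv\varphi'^*(mL')$, and put $\psi:=\varphi'\circ\varphi^{-1}$. Then $\psi^*L'\equiv L$, so $\psi^*L'$ is ample. Since $\psi$ is an isomorphism in codimension one, it identifies the section rings of the ample divisors $L'$ and $\psi^*L'$. Hence $\psi\in\Aut(X/B)$.
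\end{proof}

We have $D\sim M_0+V$, where $V$ does not dominate $B$. If $b=0$ we are done, so let $b\geq1$. A multiple of $D$ has base locus of codimension at least two. Hence $D$ is nef on every surface cut out by generic members of base point free systems. Put
\[
\delta_i:=D\cdot F^i\cdot M_0^{n-1-i}\qquad(0\leq i\leq b-1).
\]

\begin{step}\label{r2}
It is enough to bound $\delta_{b-1}$.
\end{step}

\begin{proof}[Proof of Step \ref{r2}]
Let $i\leq b-2$. Let $\Sigma$ be the surface cut out by $i$ generic members of $|F|$ and $n-2-i$ generic members of $|M_0|$. Then $F|_\Sigma$ is big. So $(cF-M_0)|_\Sigma$ is $\Q$-effective for some $c$ independent of $L$. Since $D|_\Sigma$ is nef, $\delta_i\leq c\delta_{i+1}$.
\end{proof}

\begin{step}\label{r3}
The number $\delta_{b-1}$ is bounded.
\end{step}

\begin{proof}[Proof of Step \ref{r3}]
If $e=0$, then $\varphi$ is the identity and $\delta_{b-1}\leq md$. Let $e\geq1$. Let $C$ be the regular curve cut out on $B$ by $b-1$ generic hyperplanes, and let $g:Y:=X\times_BC\to C$. The variety $Y$ is regular. The fibres of $g$ are geometrically connected and Cohen--Macaulay. Only finitely many are reducible, because $X_\eta$ is geometrically irreducible.

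Write $V|_Y=g^*T+V'$, where $T$ is a $\Q$-divisor on $C$, and $V'$ is an effective $\Q$-divisor whose support contains no whole fibre. Then $V'$ is supported on the reducible fibres.

We claim that $V'$ has finitely many possibilities. Let $\Sigma$ be the surface cut out on $Y$ by $e-1$ generic members of $|M_0|$. Its fibres over $C$ are connected, since an ample divisor on a connected projective Cohen--Macaulay scheme of dimension at least two is connected. The divisor $D|_\Sigma$ is nef, and it has the same degree as $M_0$ on each fibre. So $V'\cdot G=(D-M_0)\cdot G$ takes finitely many values for each component $G$ of a reducible fibre of $\Sigma$. By Zariski's lemma, the intersection form is negative definite on any proper subset of the components of a fibre. The claim follows.

The map $\varphi$ induces a birational self-map of $Y$ that is an isomorphism in codimension one. Hence $\vol(D|_Y)=(mL|_Y)^{e+1}\leq m^{e+1}d$. If $\deg T>0$, then $M_0|_Y+g^*T$ is ample, and
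\[
\vol(D|_Y)\geq(M_0|_Y+g^*T)^{e+1}\geq g^*T\cdot(M_0|_Y)^e.
\]
So $g^*T\cdot(M_0|_Y)^e\leq m^{e+1}d$ in all cases. Therefore
\[
\delta_{b-1}=(M_0|_Y+g^*T+V')\cdot(M_0|_Y)^e
\]
is bounded from above.
\end{proof}

The three steps prove the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f:X\to B$ be the contraction defined by the semi-ample divisor $\pm K_X$. We can take $F$ to be a positive multiple of $\pm K_X$. Then $F\cdot L^{n-1}$ is bounded. The Khovanskii--Teissier inequalities give
\[
F^i\cdot L^{n-i}\leq(F\cdot L^{n-1})^i/(L^n)^{i-1}\qquad(1\leq i\leq n).
\]
So $(L+F)^n$ is bounded, and Theorem \ref{relative} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torelli}]
We may assume $n\geq2$. Fix an ample class $L$. By Theorem \ref{main}, the orbit $\Gamma L$ is a finite union of $\Aut(X/k)$-orbits. The stabiliser of $L$ in $\Gamma$ preserves the form $(D,D')\mapsto D\cdot D'\cdot L^{n-2}$. By the Hodge index theorem this form is definite on $L^\perp$, so the stabiliser is finite.
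\end{proof}

\appendix
\section{Heights and definable functions}

We use Notation \ref{field}, with $r\geq1$. The elements $u_1,\dots,u_r$ form a $p$-basis of both $E$ and $E^s$. Define $\lambda_\alpha:E^s\to E^s$, for $\alpha\in\{0,\dots,p-1\}^r$, by
\[
a=\sum_\alpha\lambda_\alpha(a)^pu^\alpha.
\]
These functions preserve $E$.

\begin{lem}\label{ht-basic}
Let $c>0$.
\begin{enumerate}
\item If $a,b\in E$ have $\hgt_i\leq c$, then $\hgt_i$ of $a\pm b$, $ab$, $a^{-1}$ and $\lambda_\alpha(a)$ is bounded in terms of $c$.
\item Only finitely many $a\in E$ satisfy $\hgt_i(a)\leq c$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the characteristic polynomial of $a$ over $\F(u)$. The polar divisors on $\PP^1_{E_i}$ of its coefficients are dominated by the push-forward of the polar divisor of $a$. So their numerators and denominators, in lowest terms, have degree at most $\hgt_i(a)$ in $u_i$. Since $\F$ is finite, (2) follows.

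In (1), only $\lambda_\alpha$ needs an argument. Fix a basis $b_1,\dots,b_s$ of $E$ over $\F(u)$. By separability, $b_1^p,\dots,b_s^p$ is also a basis. Write $a=\sum a_jb_j^p$ with $a_j\in\F(u)$. Each $a_j$ is the trace of $a$ times a fixed element, so it has bounded degree in $u_i$. Write $a_j=A/B$ with coprime polynomials $A,B$. Then $\lambda_\alpha(a_j)=\lambda_\alpha(AB^{p-1})/B$, whose degree in $u_i$ is no larger. Finally, $\lambda_\alpha(a)=\sum\lambda_\alpha(a_j)b_j$.
\end{proof}

We regard $E^s$ as a structure in the language of fields, with constants for the $u_i$ and symbols for the $\lambda_\alpha$.

\begin{thm}[Delon \cite{Del88}, \cite{Del98}]\label{delon}
The theory of $E^s$ in this language eliminates quantifiers and imaginaries. In particular, every equivalence relation definable without parameters is the fibre relation of a function to some $(E^s)^N$ that is definable without parameters.
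\end{thm}

\begin{prop}\label{definable}
Let $\Omega\subset(E^s)^N$ and $c>0$.
\begin{enumerate}
\item Let $y:\Omega\to(E^s)^{N'}$ be definable over $E$. Then $y$ maps $\Omega\cap E^N$ into $E^{N'}$. Moreover, there is $c'$ such that, for each $i$ and $x\in\Omega\cap E^N$, the inequality $\hgt_i(x)\leq c$ implies $\hgt_i(y(x))\leq c'$.
\item Consider an equivalence relation on $\Omega$ that is definable without parameters. Only finitely many classes contain, for every $i$, a point $x_i\in E^N$ with $\hgt_i(x_i)\leq c$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $x$ be a point of $\Omega$ in an elementary extension of $E^s$. Let $E'$ be the smallest subfield that contains $E$ and $x$ and is closed under the $\lambda_\alpha$. It has $p$-basis $u$. By quantifier elimination, its separable closure is an elementary substructure, so it contains $y(x)$. Galois automorphisms over $E'$ respect the language, so they fix $y(x)$. Hence the coordinates of $y(x)$ lie in $E'$.

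By compactness, there is a finite list of expressions such that $y$ is given at each point by one of them. These expressions are built from $x$ and elements of $E$ by field operations and the $\lambda_\alpha$. Now apply Lemma \ref{ht-basic}(1).

(2) Let $y$ be the function given by Theorem \ref{delon}. On such a class, $y$ takes the single value $y(x_1)=\dots=y(x_r)$. By (1), this value has coordinates in $E$ and has bounded $\hgt_i$ for every $i$. Lemma \ref{ht-basic}(2) leaves finitely many values.
\end{proof}

\begin{thebibliography}{BMS26}

\bibitem[BMS26]{BMS26}
S.~Brandhorst, G.~Martin, T.~Schnieders, {\em The cone conjecture for Enriques surfaces in any characteristic}, arXiv:2604.05827.

\bibitem[Cao19]{Cao19}
J.~Cao, {\em Albanese maps of projective manifolds with nef anticanonical bundles}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 52} (2019).

\bibitem[Del88]{Del88}
F.~Delon, {\em Id\'eaux et types sur les corps s\'eparablement clos}, M\'em. Soc. Math. France {\bf 33} (1988).

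\bibitem[Del98]{Del98}
F.~Delon, {\em Separably closed fields}, in: Model theory and algebraic geometry, Lecture Notes in Math. {\bf 1696}, Springer, 1998.

\bibitem[EP23]{EP23}
S.~Ejiri, Zs.~Patakfalvi, {\em The Demailly--Peternell--Schneider conjecture is true in positive characteristic}, preprint, 2023.

\bibitem[FZ26]{FZ26}
J.~Fan, L.~Zhang, {\em The structure of varieties with nef anticanonical divisor in positive characteristic}, arXiv:2611.19691.

\bibitem[Ful98]{Ful98}
W.~Fulton, {\em Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Got78]{Got78}
G.~Gotzmann, {\em Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines graduierten Ringes}, Math. Z. {\bf 158} (1978).

\bibitem[Kaw97]{Kaw97}
Y.~Kawamata, {\em On the cone of divisors of Calabi--Yau fiber spaces}, Internat. J. Math. {\bf 8} (1997).

\bibitem[Kol13]{Kol13}
J.~Koll\'ar, {\em Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

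\bibitem[LM18]{LM18}
M.~Lieblich, D.~Maulik, {\em A note on the cone conjecture for K3 surfaces in positive characteristic}, Math. Res. Lett. {\bf 25} (2018).

\bibitem[MB85]{MB85}
L.~Moret-Bailly, {\em Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque {\bf 129} (1985).

\bibitem[Mor93]{Mor93}
D.~Morrison, {\em Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque {\bf 218} (1993).

\bibitem[MS14]{MS14}
M.~Musta\c{t}\u{a}, K.~Schwede, {\em A Frobenius variant of Seshadri constants}, Math. Ann. {\bf 358} (2014).

\bibitem[NN81]{NN81}
M.~S.~Narasimhan, M.~V.~Nori, {\em Polarisations on an abelian variety}, Proc. Indian Acad. Sci. Math. Sci. {\bf 90} (1981).

\bibitem[PZ19]{PZ19}
Zs.~Patakfalvi, M.~Zdanowicz, {\em On the Beauville--Bogomolov decomposition in characteristic $p\geq0$}, arXiv:1912.12742.

\bibitem[PS14]{PS14}
M.~Popa, C.~Schnell, {\em On direct images of pluricanonical bundles}, Algebra Number Theory {\bf 8} (2014).

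\bibitem[R\"os26]{Ros26}
L.~R\"osler, {\em On Seshadri constants of adjoint divisors on surfaces and threefolds in arbitrary characteristic}, arXiv:2601.16094.

\bibitem[Ser26]{Ser26}
D.~Serebrennikov, {\em Constructibility aspects of the cone conjecture}, arXiv:2604.27303.

\bibitem[Ste85]{Ste85}
H.~Sterk, {\em Finiteness results for algebraic K3 surfaces}, Math. Z. {\bf 189} (1985).

\bibitem[Sze99]{Sze99}
B.~Szendr\H{o}i, {\em Some finiteness results for Calabi--Yau threefolds}, J. London Math. Soc. {\bf 60} (1999).

\bibitem[Tan18]{Tan18}
H.~Tanaka, {\em Behavior of canonical divisors under purely inseparable base changes}, J. Reine Angew. Math. {\bf 744} (2018).

\bibitem[Tan20]{Tan20}
H.~Tanaka, {\em Abundance theorem for surfaces over imperfect fields}, Math. Z. {\bf 295} (2020).

\end{thebibliography}

\end{document}
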